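\documentclass[a4paper,11pt]{amsart}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[margin=28mm]{geometry}
\usepackage{hyperref}

\numberwithin{equation}{section}

\theoremstyle{plain}
\newtheorem{main}{Theorem}
\renewcommand{\themain}{\Alph{main}}
\newtheorem{mcor}[main]{Corollary}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}

\theoremstyle{definition}
\newtheorem*{definition*}{Definition}

\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\bP}{\mathbb{P}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\fg}{\mathfrak{g}}
\newcommand{\fh}{\mathfrak{h}}
\newcommand{\dd}{\,\mathrm{d}}
\newcommand{\SO}{\operatorname{SO}}
\newcommand{\SU}{\operatorname{SU}}
\newcommand{\SL}{\operatorname{SL}}
\newcommand{\Ad}{\operatorname{Ad}}
\newcommand{\Isom}{\operatorname{Isom}}
\newcommand{\actson}{\curvearrowright}
\newcommand{\eps}{\varepsilon}

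\begin{document}

\title{Local spectral gap in perfect Lie groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $\Gamma$ be a countable dense subgroup of a connected Lie group $G$. We prove that the translation action $\Gamma\actson G$ has local spectral gap if and only if the Lie algebra of $G$ is perfect and the action on the adjoint semisimple quotient of $G$ has local spectral gap. For $G=\Isom(\R^d)$ this recovers a theorem of Boutonnet and Ioana. We then give a necessary and sufficient condition for the semisimple case which can be checked one simple factor at a time. It follows that for a perfect group $G$, local spectral gap holds when the images of $\Gamma$ in the simple quotients have algebraic entries, and when these quotients are compact and the action on each of them has spectral gap. The second statement allows isomorphic factors, as in $\SU(2)\times\SU(2)$.
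\end{abstract}

\maketitle

\section{Introduction}

The purpose of this paper is to study, for an arbitrary connected Lie group $G$, which countable dense subgroups $\Gamma<G$ act on $G$ with {\it local spectral gap}. We remove the radical of $G$ from the question, and then separate the simple factors from each other. We begin with the definition and with the known results.

\begin{definition*}[\cite{BISG17}]
Let $\Gamma\actson(X,m)$ be a measure preserving action of a countable group, and let $B\subset X$ have finite positive measure. The action has {\it local spectral gap} with respect to $B$ if, for some finite set $F\subset\Gamma$ and some $\kappa>0$,
\begin{equation}\tag{LSG}
\|f\|_{2,B}\leq\kappa\max_{\gamma\in F}\|\gamma\cdot f-f\|_{2,B}\quad\text{for all $f\in L^2(X)$ such that $\int_Bf\dd m=0$.}
\end{equation}
Here $\gamma\cdot f(x)=f(\gamma^{-1}x)$ and $\|f\|_{2,B}=\|1_Bf\|_2$.
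\end{definition*}

We take $\Gamma$ dense in $G$, acting by left translations on $X=G$ with a left Haar measure, and $B$ bounded with non-empty interior. The choice of $B$ is then irrelevant. For compact $G$ one obtains the usual notion of spectral gap.

For simple groups, local spectral gap holds when $\Ad(\Gamma)$ has algebraic entries in some basis. This is due to Bourgain and Gamburd \cite{BG08,BG12} for $\SU(d)$, to Benoist and de Saxc\'e \cite{BdS16} for compact groups, and to Boutonnet, Ioana and Salehi Golsefidy \cite{BISG17} in general. Machado and Yifrach \cite{MY26} recently proved it, with no assumption on the entries, for the projections to $\SL_2(\R)$ of certain discrete subgroups of products.

Two earlier results relate a non-simple group to its quotients. Building on work of Lindenstrauss and Varj\'u \cite{LV16}, Boutonnet and Ioana \cite{BI20} showed that a dense subgroup of $\Isom(\R^d)=\R^d\rtimes\SO(d)$, $d\geq3$, has local spectral gap if its image in $\SO(d)$ has spectral gap. Their proof uses the compactness of $\SO(d)$, its transitivity on spheres, and the amenability of $\Isom(\R^d)$. Golsefidy, Mallahi-Karai and Mohammadi \cite{GMM24} showed that a random walk on a product of two compact simple groups which are {\it not locally isomorphic} has spectral gap if both marginals do.

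Our first theorem extends the main result of \cite{BI20} to all connected Lie groups. We call $G$ {\it perfect} if its Lie algebra satisfies $\fg=[\fg,\fg]$. Dividing $G$ by its solvable radical, and the result by its center, we obtain a group
\[\bar G=G_1\times\dots\times G_\ell,\]
where the $G_i$ are connected simple Lie groups with trivial center. We write $\theta:G\to\bar G$ and $\theta_i:G\to G_i$ for the quotient maps.

\begin{main}\label{A}
Let $\Gamma$ be a countable dense subgroup of a connected Lie group $G$.

Then $\Gamma\actson G$ has local spectral gap if and only if $G$ is perfect and $\theta(\Gamma)\actson\bar G$ has local spectral gap.
\end{main}

The group $G$ need not be amenable or linear, and its radical need not be abelian. For instance, the theorem applies to $\R^d\rtimes\SL_d(\R)$ for $d\geq 2$, to the connected Poincar\'e group, and to the semidirect product of a Heisenberg group by the symplectic group. Perfectness plays a similar role for expansion in finite groups, see \cite{SGV12,SGS}.

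The second theorem passes from $\bar G$ to its simple factors.

\begin{main}\label{B}
Let $\Gamma$ be a countable dense subgroup of a connected perfect Lie group $G$. Assume that for each $1\leq i\leq\ell$ one of the following conditions holds.
\begin{enumerate}
\item The group $\bar G$ is compact, and $\theta_i(\Gamma)\actson G_i$ has spectral gap.
\item The group $\Ad(\theta_i(\Gamma))$ has algebraic entries in some basis of the Lie algebra of $G_i$.
\item Every countable dense subgroup of $G_i$ acts on $G_i$ with local spectral gap.
\end{enumerate}
Then $\Gamma\actson G$ has local spectral gap.
\end{main}

Recall that $\bar G$ is compact exactly when $G$ is amenable. So by (1), a dense subgroup of a connected amenable Lie group has local spectral gap if and only if the group is perfect and there is spectral gap in each simple quotient. Even for $\Isom(\R^4)$, where $\bar G=\SO(3)\times\SO(3)$, this asks for less than \cite{BI20} does. In contrast with \cite{GMM24}, we allow any number of factors, and they may be isomorphic. On the other hand, \cite{GMM24} also treats $p$-adic groups and bounds the gap in terms of the gaps of the marginals. No such bound exists for isomorphic factors, since the generators may be close to the diagonal.

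Condition (2) extends the main theorem of \cite{BISG17} from simple to perfect groups, with no arithmetic assumption in the direction of the radical. By Theorem \ref{A}, it cannot be extended to any other connected Lie group.

One would like to know that {\it every} countable dense subgroup of a connected perfect Lie group has local spectral gap. We do not prove this. To our knowledge it is open even for almost every pair in $\SU(2)$, see \cite{PS26}. Condition (3) shows that the statement for perfect groups is equivalent to the statement for simple groups.

Theorem \ref{B} is derived from a criterion for products. It involves the following variant of the restricted spectral gap of \cite{BY13,BISG17}. Fix a left-invariant Riemannian metric on $G$. Let $B_r$ be the closed ball of radius $r$ around $1$, and let $\cM_r$ be the set of probability measures on $\Gamma\cap B_r$. For a unitary representation $\pi$ of $G$, a probability measure $\mu$ on $\Gamma$ and a vector $\xi$, put
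\[D_\mu(\xi)=\Big(\sum_{\gamma\in\Gamma}\mu(\gamma)\|\pi(\gamma)\xi-\xi\|^2\Big)^{1/2}.\]

\begin{definition*}
The representation $\pi$ has {\it restricted gap} (with respect to $\Gamma$) if there is $C>0$ such that for every $\eps>0$ one can find $\mu\in\cM_\eps$ and $r>0$ with
\begin{equation}\tag{RG}\label{RG}
\|\pi(h)\xi-\xi\|\leq C\,D_\mu(\xi)+\eps\|\xi\|\quad\text{for all vectors $\xi$ and all $h\in B_r$.}
\end{equation}
\end{definition*}

\begin{main}\label{C}
Let $G=G_1\times\dots\times G_\ell$ be a product of connected simple Lie groups with trivial center, and let $\Gamma<G$ be a countable dense subgroup.

Then $\Gamma\actson G$ has local spectral gap if and only if, for each $i$, the representation of $G$ on $L^2(G_i)$ has restricted gap.
\end{main}

The measures in this criterion must be supported near the identity of $G$, and not only of $G_i$. When $G$ is non-compact and $\ell\geq2$, we do not know whether local spectral gap on each $G_i$ is enough to produce them.

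Let us describe the proofs. For Theorem \ref{A} we decompose functions according to the characters of an abelian normal subgroup. As in \cite{LV16,BI20}, two almost invariant functions of modulus one can be multiplied so as to subtract their frequencies. We use this to show that such a function is an approximate eigenvector for all small right translations. Perfectness forces the eigenvalues to be trivial, and compactness follows. For Theorem \ref{C} we view a function on a product of two groups as a Hilbert--Schmidt operator $T$. Each of the operators $|T|$ and $|T^*|$ involves only one factor. Comparing them shows that $T$ is almost invariant under certain commutators, which is impossible at high frequency. These two proofs, and those of cases (1) and (3) of Theorem \ref{B}, use no sum-product estimates. Case (2) relies on \cite[Theorem 6.7]{BISG17}.

We end with some consequences.

\begin{mcor}\label{D}
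A connected Lie group has a countable dense subgroup with local spectral gap if and only if it is perfect. Moreover, if $\Gamma<G$ are as in Theorem \ref{B}, then:
\begin{enumerate}
\item The action $\Gamma\actson G$ is strongly ergodic.
\item Every $\Gamma$-invariant finitely additive measure with values in $[0,\infty)$ on the bounded measurable subsets of $G$ is a multiple of the Haar measure.
\item For every compact set $K\subset G$ there are a finite set $F\subset\Gamma$ and $\kappa>0$ such that $\sup_{g\in K}\|g\cdot f-f\|_2\leq\kappa\max_{\gamma\in F}\|\gamma\cdot f-f\|_2$ for all $f\in L^2(G)$.
\item If $H<G$ is closed and $G/H$ has an invariant Radon measure, then $\Gamma\actson G/H$ has local spectral gap with respect to every bounded measurable set with non-empty interior.
\end{enumerate}
\end{mcor}

In particular, the Banach--Ruziewicz problem for left translations has a positive answer on every connected perfect Lie group.

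\section{Preliminaries}

\subsection{General notations}\label{notations}

Throughout, $G$ is a connected Lie group and $\Gamma<G$ is a countable dense subgroup. A subset of a locally compact space is {\it bounded} if its closure is compact. We write $[g,h]=g^{-1}h^{-1}gh$ and $\rho(h)f(x)=f(xh)$. The distance from $g$ to $1$ is denoted by $|g|$, so that
\[|g^{-1}|=|g|,\qquad |gh|\leq|g|+|h|,\qquad |ghg^{-1}|\leq\|\Ad(g)\|\,|h|,\qquad\|\Ad(g)\|\leq e^{C|g|}.\]
On a direct product we use a product metric. The letter $C$ stands for constants which may change from line to line.

If \eqref{RG} holds for $\pi$, then by Minkowski's inequality it holds for every multiple of $\pi$, with the same data. If $\mu$ is the average of $\mu_1,\dots,\mu_p$, then $D_{\mu_j}\leq\sqrt p\,D_\mu$. To prove restricted gap it suffices to obtain \eqref{RG}, with a fixed $C$, for a family of measures along which both the radius of the support and the coefficient of $\|\xi\|$ tend to $0$.

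If $G$ is perfect, then elements close enough to $1$ whose logarithms generate $\fg$ generate a dense subgroup \cite[Theorem 2.1]{BrG03}. So a non-empty open subset of $G^{\dim G}$ consists of tuples which generate dense subgroups. In particular, $\Gamma$ contains a finitely generated dense subgroup.

\subsection{Almost invariant sequences}

Let $X=G/H$ be a homogeneous space with an invariant Radon measure. A sequence $(f_n)$ in $L^2_{\rm loc}(X)$ is {\it almost invariant} if it is bounded in $L^2_{\rm loc}(X)$ and $\gamma\cdot f_n-f_n\to0$ in $L^2_{\rm loc}(X)$ for every $\gamma\in\Gamma$. It is {\it trivial} if $f_n-c_n\to0$ in $L^2_{\rm loc}(X)$ for some constants $c_n$.

\begin{lemma}\label{seq}
Let $B\subset X$ be a bounded measurable set with non-empty interior.
\begin{enumerate}
\item If $\|f_n\|_{2,B}$ is bounded and $\|\gamma\cdot f_n-f_n\|_{2,B}\to0$ for all $\gamma\in\Gamma$, then $(f_n)$ is almost invariant.
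\item The action $\Gamma\actson X$ has local spectral gap with respect to $B$ if and only if every almost invariant sequence is trivial.
\item An almost invariant sequence which is relatively compact in $L^2_{\rm loc}(X)$ is trivial.
\item If $\Gamma\actson G$ has local spectral gap, then so does $\Gamma\actson X$.
\end{enumerate}
\end{lemma}

\begin{proof}
Every compact set is covered by finitely many translates $\gamma B$, and $\|f\|_{2,\gamma B}=\|\gamma^{-1}\cdot f\|_{2,B}$. This proves (1). It also shows that an almost invariant sequence with $\|f_n\|_{2,B}\to0$ tends to $0$ in $L^2_{\rm loc}(X)$. As (LSG) only involves the values of $f$ on a bounded set, it extends to $L^2_{\rm loc}(X)$, and (2) follows. A limit point of an almost invariant sequence is $\Gamma$-invariant, hence $G$-invariant, hence constant. This proves (3). Finally, pulling back functions embeds $L^2_{\rm loc}(X)$ topologically and equivariantly in $L^2_{\rm loc}(G)$, which gives (4).
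\end{proof}

By the Kolmogorov--Riesz theorem, a bounded sequence $(f_n)$ in $L^2_{\rm loc}(G)$ is relatively compact if $\rho(h_n)f_n-f_n\to0$ for every sequence $h_n\to1$. The same is true with left translations.

The action $\Gamma\actson G$ is {\it strongly ergodic} if every almost invariant sequence of indicator functions is trivial. This is equivalent to local spectral gap by \cite[Theorem 7.1]{BISG17}; see \cite{Mar18} for arbitrary ergodic measure preserving actions.

\subsection{Commutators}

\begin{lemma}\label{comm}
Let $H$ be a connected perfect Lie group of dimension $d$, and let $U$ be a neighborhood of $1$. There are non-empty bounded open sets $U_1,\dots,U_d\subset U$, vectors $Y_1,\dots,Y_d\in\fh$ and $C>0$ with the following property. Given $g_j\in U_j$, every $h$ close enough to $1$ can be written as
\[h=[g_1,\exp(t_1Y_1)]\cdots[g_d,\exp(t_dY_d)],\quad\text{with }|t_j|\leq C|h|.\]
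In particular, up to finitely many terms, every sequence tending to $1$ in $H$ is a product of $d$ commutators of sequences tending to $1$.
\end{lemma}

\begin{proof}
Choose $Z_j,Y_j\in\fh$ such that the brackets $[Z_j,Y_j]$ form a basis. The partial derivatives at $t=0$ of the displayed product are the vectors $Y_j-\Ad(g_j)^{-1}Y_j$. For $g_j=\exp(sZ_j)$ they equal $s[Z_j,Y_j]+O(s^2)$, so they form a basis if $s>0$ is small. Fix such an $s$, let $U_j$ be a small neighborhood of $\exp(sZ_j)$, and apply the inverse function theorem. The last assertion follows by letting $U$ shrink slowly along the sequence.
\end{proof}

\subsection{A frequency decomposition}\label{freq}

Let $G=G_1\times\dots\times G_\ell$ be as in Theorem \ref{C}, let $H$ be the product of some of the factors, and let $\pi$ be a unitary representation of $G$. Take an orthonormal basis $(X_j)$ of $\fh$. The quadratic form $\|\xi\|^2+\sum_j\|\mathrm d\pi(X_j)\xi\|^2$ is closed on the space of $C^1$ vectors for $H$. So it equals $\|\Lambda\xi\|^2$ for a self-adjoint operator $\Lambda\geq1$. Integration along a geodesic gives
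\begin{equation}\label{upper}
\|\pi(h)\xi-\xi\|\leq|h|\,\|\Lambda\xi\|\quad\text{for all }h\in H.
\end{equation}
We denote by $\cH_k$ the spectral subspace of $\Lambda$ for the interval $[k,3k]$. In the next lemma, $a$ and $C$ depend only on $G$.

\begin{lemma}\label{loc}
There are $a,C>0$ such that the following hold.
\begin{enumerate}
\item If $k\geq a$ and $\xi\in\cH_k$, then $\|\xi\|\leq2\sup_{h\in H\cap B_{a/k}}\|\pi(h)\xi-\xi\|$.
\item Let $\mu\in\cM_\eps$ and $A,k_0\geq1$. Assume that $\|\xi\|\leq A\,D_\mu(\xi)$ for all $k\geq k_0$ and $\xi\in\cH_k$. Then there is $r>0$ such that
\[\|\pi(h)\xi-\xi\|\leq2A\,D_\mu(\xi)+CA\eps\|\xi\|\quad\text{for all vectors $\xi$ and all $h\in H\cap B_r$.}\]
\end{enumerate}
\end{lemma}

\begin{proof}
(1) For $0<r\leq1$ there is a smooth probability density $\phi$ on $H$, supported in $B_r$, whose first derivatives have $L^1$-norm $O(1/r)$. Thus $\|\Lambda\pi(\phi)\|\leq C/r$. Put $a=2C$ and $r=a/k$. For $\xi\in\cH_k$ we get
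\[|\langle\pi(\phi)\xi,\xi\rangle|\leq\|\Lambda\pi(\phi)\xi\|\,\|\Lambda^{-1}\xi\|\leq\tfrac12\|\xi\|^2.\]
Hence $\|\pi(\phi)\xi-\xi\|\geq\|\xi\|/2$, which implies (1).

(2) For $g\in G$ we have $\mathrm d\pi(X)\pi(g)=\pi(g)\,\mathrm d\pi(\Ad(g)^{-1}X)$. Therefore, in the sense of forms,
\[e^{-2C|g|}\Lambda^2\leq\pi(g)^{-1}\Lambda^2\pi(g)\leq e^{2C|g|}\Lambda^2.\]
Put $L=\log\Lambda$. Since the logarithm is operator monotone, $\pi(g)^{-1}L\pi(g)$ differs from $L$ by a self-adjoint operator of norm at most $C|g|$. By Duhamel's formula,
\[\|e^{isL}\pi(g)-\pi(g)e^{isL}\|\leq C|s|\,|g|\quad\text{for all }s\in\R.\]
Fix a real function $\beta\in C_c^\infty((0,1))$ with $\|\beta\|_2=1$, and put $P_t=\beta(L-t)$. The range of $P_t$ lies in $\cH_{e^t}$, and $\int_\R\|P_t\xi\|^2\dd t=\|\xi\|^2$. Plancherel's theorem in the variable $t$ gives
\[\int_\R\|(P_t\pi(g)-\pi(g)P_t)\xi\|^2\dd t=\int_\R|\hat\beta(s)|^2\,\|(e^{isL}\pi(g)-\pi(g)e^{isL})\xi\|^2\dd s\leq C|g|^2\|\xi\|^2.\]
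It follows that $\big(\int_\R D_\mu(P_t\xi)^2\dd t\big)^{1/2}\leq D_\mu(\xi)+C\eps\|\xi\|$. Let $\xi'=1_{[3k_0,\infty)}(\Lambda)\xi$. The assumption yields
\[\|\xi'\|\leq\Big(\int_{\log k_0}^\infty\|P_t\xi\|^2\dd t\Big)^{1/2}\leq A\,D_\mu(\xi)+CA\eps\|\xi\|.\]
Applying \eqref{upper} to $\xi-\xi'$, we get $\|\pi(h)\xi-\xi\|\leq2\|\xi'\|+3k_0|h|\,\|\xi\|$. So we may take $r=\eps/(3k_0)$.
\end{proof}

\section{Main technical results}

This section contains two permanence results, one for abelian extensions and one for direct products. They are independent of each other.

\subsection{Abelian extensions}

\begin{theorem}\label{ext}
Assume that $G$ is perfect, and let $V<G$ be a closed abelian normal subgroup. If $\Gamma\actson G/V$ has local spectral gap, then so does $\Gamma\actson G$.
\end{theorem}

We do not assume that $V$ is connected or that the extension splits. Put $Q=G/V$, let $q:G\to Q$ be the quotient map, and choose a Borel section $s:Q\to G$ which maps bounded sets to bounded sets. The bijection $(y,v)\mapsto s(y)v$ from $Q\times V$ to $G$ identifies the bounded sets, and carries the product of Haar measures to a Haar measure.

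Let $\hat V$ be the dual group of $V$. It carries the continuous action of $G$ given by $h\chi(v)=\chi(h^{-1}vh)$. We say that a Borel function $u$ on $G$ has {\it frequency} $\chi\in\hat V$ if $u(xv)=\chi(v)u(x)$ for all $x\in G$ and $v\in V$. In this case $|u|$ is a function on $Q$, the left translates of $u$ have frequency $\chi$, and $\rho(h)u$ has frequency $h\chi$.

\begin{lemma}\label{char}
Under the assumptions of Theorem \ref{ext}, let $(u_n)$ be an almost invariant sequence on $G$ such that $\inf_n\|u_n\|_{2,B}>0$ for some bounded set $B$. If $u_n$ has frequency $\chi_n$, then $\chi_n\to1$ in $\hat V$.
\end{lemma}

\begin{proof}
The sequence $(|u_n|)$ is almost invariant on $Q$. Hence $|u_n|-c_n\to0$, for positive constants $c_n$ bounded away from $0$. Write $u_n=|u_n|u_n'$, where $u_n'$ has modulus $1$ and frequency $\chi_n$. Then $u_n-c_nu_n'\to0$, so $(u_n')$ is almost invariant. We may therefore assume that $|u_n|=1$.

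Call a sequence {\it admissible} if it is almost invariant and each of its terms has modulus $1$ and has a frequency. Subsequences of admissible sequences are admissible. If $(u_n)$ is admissible with frequencies $\chi_n$, and $h_n\to1$, then
\begin{equation}\label{wn}
w_n=\rho(h_n)u_n\cdot\overline{u_n}\quad\text{is admissible, with frequencies }(h_n\chi_n)\overline{\chi_n}.
\end{equation}

\smallskip
\noindent{\bf Claim.} Let $(u_n)$ be admissible with frequencies $\chi_n$. If $(h_n\chi_n)\overline{\chi_n}\to1$ for every sequence $h_n\to1$, then $\chi_n\to1$.
\smallskip

Let $h_n\to1$ and define $w_n$ by \eqref{wn}. The frequencies of $w_n$ tend to $1$, so $w_n-w_n\circ s\circ q\to0$ uniformly on bounded sets. Thus $(w_n\circ s)$ is almost invariant on $Q$, and hence trivial. This gives constants $z_n$ of modulus $1$ such that
\[\rho(h_n)u_n-z_nu_n\to0\quad\text{in }L^2_{\rm loc}(G).\]
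The sequence $(z_n)$ is unique modulo sequences tending to $1$. So $(h_n)\mapsto(z_n)$ defines a homomorphism from the group of sequences tending to $1$ in $G$ to an abelian group. It is unaffected by changing finitely many terms, and is therefore trivial by Lemma \ref{comm}.

We conclude that $\rho(h_n)u_n-u_n\to0$ whenever $h_n\to1$. So $(u_n)$ is relatively compact, and it is trivial by Lemma \ref{seq}(3). It follows that $\rho(v)u_n-u_n=(\chi_n(v)-1)u_n$ tends to $0$ in $L^2_{\rm loc}(G)$, uniformly for $v$ in compact subsets of $V$. This proves the claim.

\smallskip
By continuity of the action on $\hat V$, the hypothesis of the claim is automatic when $(\chi_n)$ is bounded. So the frequencies of an admissible sequence tend to $1$ as soon as they are bounded.

It remains to check that the hypothesis of the claim always holds. Otherwise, after passing to a subsequence, there are $X_n\to0$ in $\fg$ and a compact neighborhood $N$ of $1$ in $\hat V$ such that $(\exp(X_n)\chi_n)\overline{\chi_n}\notin N$. The path $t\mapsto(\exp(tX_n)\chi_n)\overline{\chi_n}$ starts at $1$, so it meets the boundary $\partial N$ at some time $t_n\in[0,1]$. Taking $h_n=\exp(t_nX_n)$ in \eqref{wn}, we obtain an admissible sequence with frequencies in $\partial N$. These are bounded and do not tend to $1$, a contradiction.
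\end{proof}

To pass from a single frequency to general functions we cut off along $V$. This use of amenability comes from \cite{Ma82} and \cite[Lemma 4.1]{BI20}, but here only $V$ has to be amenable.

\begin{proof}[Proof of Theorem \ref{ext}]
It suffices to prove strong ergodicity. Let $(f_n)$ be an almost invariant sequence with $|f_n|\leq1$. We first show that for every compact set $K\subset V$ and all $v_n\in K$,
\begin{equation}\label{Vinv}
\rho(v_n)f_n-f_n\to0\quad\text{in }L^2_{\rm loc}(G).
\end{equation}

Fix a compact set $A\subset Q$ with non-empty interior, and normalize the Haar measure of $Q$ so that $A$ has measure $1$. Let $\eps>0$ and $N=\{\chi\in\hat V:\sup_K|\chi-1|\leq\eps\}$. There are a finite set $F\subset\Gamma$ and $\kappa>0$ such that
\begin{equation}\label{twisted}
\int_A|u|^2\leq\kappa\sum_{\gamma\in F}\int_A|\gamma\cdot u-u|^2
\end{equation}
for every $u\in L^2_{\rm loc}(G)$ with frequency outside $N$. Indeed, $B=s(A)V_0$ has non-empty interior if $V_0\subset V$ is a large compact neighborhood of $1$. If \eqref{twisted} failed for all $F$ and $\kappa$, then Lemma \ref{seq}(1), applied to $B$, would give a sequence contradicting Lemma \ref{char}.

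Write $\|\cdot\|_A$ for the $L^2$-norm on $q^{-1}(A)$. Let $f$ be a bounded Borel function on $G$, supported in $s(Q)V_1$ for some compact set $V_1\subset V$. The function $u_\chi(x)=\int_Vf(xv)\overline{\chi(v)}\dd v$ has frequency $\chi$, and the map $f\mapsto u_\chi$ commutes with left translations. We apply \eqref{twisted} to $u_\chi$ for $\chi\notin N$, and Plancherel's theorem on each coset of $V$. This gives
\begin{equation}\label{planch}
\|\rho(v)f-f\|_A^2\leq\eps^2\|f\|_A^2+4\kappa\sum_{\gamma\in F}\|\gamma\cdot f-f\|_A^2\quad\text{for all }v\in K.
\end{equation}

Let $\eta>0$. The elements $s(\gamma^{-1}y)^{-1}\gamma^{-1}s(y)$, for $\gamma\in F$ and $y\in A$, form a bounded subset of $V$. Since $V$ is abelian, there is $\phi_0\in C_c(V)$ with $\|\phi_0\|_2=1$ which is moved by at most $\eta$ in $L^2(V)$ by these elements and by those of $K$. Put $\phi(s(y)v)=\phi_0(v)$. Then
\[\|\phi\|_A=1,\qquad\|\gamma\cdot\phi-\phi\|_A\leq\eta\quad(\gamma\in F),\qquad\|\rho(v)\phi-\phi\|_A\leq\eta\quad(v\in K).\]
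In particular, $\limsup_n\|\gamma\cdot(\phi f_n)-\phi f_n\|_A\leq\eta$ for $\gamma\in F$. Applying \eqref{planch} to $\phi f_n$, we get
\[\limsup_n\|\phi\,(\rho(v_n)f_n-f_n)\|_A\leq\eta+(\eps^2+4\kappa|F|\eta^2)^{1/2}.\]
The sequence $|\rho(v_n)f_n-f_n|^2$ is uniformly bounded and almost invariant. Each of its weak$^*$ limit points in $L^\infty(G)$ is thus a constant $b\geq0$, and $\sqrt b$ is at most the left side of the last inequality. Letting $\eta\to0$ and then $\eps\to0$, we find $b=0$. This proves \eqref{Vinv}.

Finally, let $\bar f_n(y)$ be the average of $f_n(s(y)v)$ over $v\in V_0$. For compact sets $A'\subset Q$ and $K\subset V$, Jensen's inequality gives
\[\|f_n-\bar f_n\circ q\|_{2,s(A')K}^2\leq C\int_{K^{-1}V_0}\|\rho(v)f_n-f_n\|_{2,s(A')K}^2\dd v,\]
and the right side tends to $0$ by \eqref{Vinv}. So $(\bar f_n)$ is almost invariant on $Q$. It is therefore trivial, and so is $(f_n)$.
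\end{proof}

\subsection{Direct products}

Let $G$ be as in Theorem \ref{C}. Let $H_1$ and $H_2$ be the products of two disjoint families of factors, and let $\lambda_1$ and $\lambda_2$ be the representations of $G$ on $L^2(H_1)$ and $L^2(H_2)$.

\begin{theorem}\label{prod}
If $\lambda_1$ and $\lambda_2$ have restricted gap, then so does the representation $\pi$ of $G$ on $L^2(H_1\times H_2)$.
\end{theorem}

Viewing functions as integral kernels, we realize $\pi$ on the space of Hilbert--Schmidt operators $T:L^2(H_1)\to L^2(H_2)$, with $\pi(g)T=\lambda_2(g)T\lambda_1(g)^{-1}$. In this subsection $\|T\|$ is the Hilbert--Schmidt norm, and $|T|=(T^*T)^{1/2}$. We will use the inequality of Araki and Yamagami \cite{AY81}:
\begin{equation}\label{AY}
\big\|\,|S|-|T|\,\big\|\leq\sqrt2\,\|S-T\|.
\end{equation}
Operators on $L^2(H_i)$ act diagonally on $L^2(H_i)^{\oplus2}$. The conjugation representation of $G$ on the Hilbert--Schmidt operators of $L^2(H_i)^{\oplus2}$ is a multiple of $\lambda_i$, by Fell's absorption principle.

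Fix $0<\eps<1$. By averaging two measures, we find $\mu\in\cM_\eps$ and $0<r\leq1$ such that \eqref{RG} holds for all multiples of $\lambda_1$ and of $\lambda_2$. None of the constants $C$ below depends on $\eps$, $\mu$ or $r$.

\begin{lemma}\label{key}
Let $h\in H_2\cap B_r$, and let $\gamma\in G$ have its $H_1$-component in $B_r$. Then for every $T$,
\[\|\pi([\gamma,h])T-T\|\leq C\big(D_\mu(T)+D_\mu(\pi(\gamma)T)+D_\mu(\pi(h)T)+\eps\|T\|\big).\]
\end{lemma}

\begin{proof}
Denote by $E$ the sum in parentheses. Put $u=\lambda_2(h)$ and $T'=\pi(\gamma)T$, so that $\pi(h)T=uT$ and $\pi(h\gamma)T=uT'$.

We first replace $u$ by an operator on $L^2(H_1)$. Consider the column operator
\[M=\begin{pmatrix}T\\T'\end{pmatrix}:L^2(H_1)\to L^2(H_2)^{\oplus2}.\]
Write its polar decomposition as $M=PW$, where $P=|M^*|$ and $W$ is a partial isometry with $PWW^*=P$. If $\pi(g)$ is applied to both entries of $M$, then $P$ is replaced by $\lambda_2(g)P\lambda_2(g)^{-1}$. So \eqref{AY} gives $D_\mu(P)\leq\sqrt2\,(D_\mu(T)+D_\mu(T'))$ in the conjugation representation. Also $\|P\|=\sqrt2\,\|T\|$. By \eqref{RG} for a multiple of $\lambda_2$, we get $\|uP-Pu\|\leq CE$. The contraction $w=W^*uW$ of $L^2(H_1)$ satisfies $uM-Mw=(uP-Pu)W$. Hence
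\begin{equation}\label{transfer}
\|uT-Tw\|\leq CE\qquad\text{and}\qquad\|uT'-T'w\|\leq CE.
\end{equation}

Next, consider the row operators
\[R=\begin{pmatrix}T&\pi(h)T\end{pmatrix},\qquad R'=\begin{pmatrix}T'&\pi(\gamma h)T\end{pmatrix}\]
from $L^2(H_1)^{\oplus2}$ to $L^2(H_2)$. We have $|R'|=\lambda_1(\gamma)|R|\lambda_1(\gamma)^{-1}$. As above, \eqref{AY} gives $D_\mu(|R|)\leq\sqrt2\,(D_\mu(T)+D_\mu(\pi(h)T))$. The operator $\lambda_1(\gamma)$ only depends on the $H_1$-component of $\gamma$. So \eqref{RG} for a multiple of $\lambda_1$ yields $\|\,|R'|-|R|\,\|\leq CE$.

The column $z=\binom{-w}{1}$ has operator norm at most $\sqrt2$. Therefore
\[\|\pi(\gamma h)T-T'w\|=\|R'z\|=\|\,|R'|z\|\leq\|\,|R|z\|+CE=\|uT-Tw\|+CE.\]
Together with \eqref{transfer}, this gives $\|\pi(\gamma h)T-\pi(h\gamma)T\|\leq CE$, as required.
\end{proof}

\begin{proof}[Proof of Theorem \ref{prod}]
Apply Lemma \ref{comm} to $H=U=H_2$. This gives open sets $U_j$ and vectors $Y_j$, $1\leq j\leq d$, which do not depend on $\eps$. Since $\Gamma$ is dense in $G$, there is $\gamma_j\in\Gamma$ whose $H_2$-component lies in $U_j$ and whose component in the product of the remaining factors lies in $B_r$. Let $\mu_j$ be the image of $\mu$ under $g\mapsto\gamma_j^{-1}g\gamma_j$. As $|\gamma_j|\leq C$, we have $\mu_j\in\cM_{C\eps}$. Moreover,
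\begin{equation}\label{conj}
D_\mu(\pi(\gamma_j)T)=D_{\mu_j}(T).
\end{equation}
Let $\nu_2\in\cM_{C\eps}$ be the average of $\mu,\mu_1,\dots,\mu_d$.

We use the spaces $\cH_k$ of Section \ref{freq}, for $\pi$ and $H=H_2$. Let $k$ be large, let $T\in\cH_k$, and let $h\in H_2\cap B_{a/k}$. By Lemma \ref{comm},
\[h=[\gamma_1,h_1]\cdots[\gamma_d,h_d],\quad\text{where }h_j=\exp(t_jY_j)\in H_2\cap B_r\text{ and }|t_j|\leq C/k.\]
For $g\in B_\eps$ we have $gh_jg^{-1}=\exp(t_j\Ad(g)Y_j)$. So $h_j^{-1}gh_jg^{-1}$ lies in $H_2\cap B_{C\eps/k}$, and \eqref{upper} gives
\[\|\pi(gh_j)T-\pi(h_j)T\|\leq\|\pi(g)T-T\|+\|\pi(h_j^{-1}gh_jg^{-1})T-T\|\leq\|\pi(g)T-T\|+C\eps\|T\|.\]
Thus $D_\mu(\pi(h_j)T)\leq D_\mu(T)+C\eps\|T\|$. Combining this with \eqref{conj} and Lemma \ref{key}, we get
\[\|\pi(h)T-T\|\leq\sum_{j=1}^d\|\pi([\gamma_j,h_j])T-T\|\leq C\,D_{\nu_2}(T)+C\eps\|T\|.\]
By Lemma \ref{loc}(1), $\|T\|\leq C\,D_{\nu_2}(T)+C\eps\|T\|$. If $\eps$ is small enough, the last term can be absorbed, so $\|T\|\leq C\,D_{\nu_2}(T)$ for all large $k$ and all $T\in\cH_k$. Lemma \ref{loc}(2) now shows that
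\[\|\pi(h)T-T\|\leq C\,D_{\nu_2}(T)+C\eps\|T\|\]
for {\it every} $T$ and every $h$ in some neighborhood of $1$ in $H_2$.

Exchanging $H_1$ and $H_2$, we obtain $\nu_1\in\cM_{C\eps}$ with the same property for $H_1$. Since $\pi$ factors through $H_1\times H_2$, the measures $(\nu_1+\nu_2)/2$ show that $\pi$ has restricted gap.
\end{proof}

\section{Proofs of the main results}

We derive Theorems \ref{A} and \ref{C} from the two results of the previous section. We then deduce Theorem \ref{B} and Corollary \ref{D}.

\subsection{Proof of Theorem \ref{A}}

Assume that $G$ is perfect and that $\theta(\Gamma)\actson\bar G$ has local spectral gap. The group $N_0=\ker\theta$ is solvable. So the closed subgroups $N_{j+1}=\overline{[N_j,N_j]}$, which are normal in $G$, are eventually trivial. Each $G/N_{j+1}$ is a connected perfect Lie group, and $N_j/N_{j+1}$ is a closed abelian normal subgroup of it. By Theorem \ref{ext} and induction, $\Gamma\actson G/N_j$ has local spectral gap for every $j$. Hence so does $\Gamma\actson G$.

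Conversely, local spectral gap passes from $G$ to $\bar G$ by Lemma \ref{seq}(4). It remains to show that it fails if $G$ is not perfect. In this case the universal cover $\tilde G$ has a continuous surjective homomorphism $\alpha:\tilde G\to\R$. The preimage $\tilde\Gamma<\tilde G$ of $\Gamma$ is countable. By Dirichlet's theorem, there are $t_n\to\infty$ such that $e^{it_n\alpha(\gamma)}\to1$ for all $\gamma\in\tilde\Gamma$.

Let $s:G\to\tilde G$ be a Borel section which is smooth near $1$, and put $f_n(x)=e^{it_n\alpha(s(x))}$. For $\gamma\in\Gamma$ and $x\in G$ we have $s(\gamma x)s(x)^{-1}\in\tilde\Gamma$, so $f_n(\gamma x)-f_n(x)\to0$. By dominated convergence, $(f_n)$ is almost invariant. But $|f_n|=1$, while $f_n\to0$ weakly on a neighborhood of $1$ by the Riemann--Lebesgue lemma. So $(f_n)$ is not trivial. \qed

\subsection{Proof of Theorem \ref{C}}

Assume that the representation of $G$ on each $L^2(G_i)$ has restricted gap. By Theorem \ref{prod} and induction, so does the left regular representation of $G$.

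Let $(f_n)$ be almost invariant, let $\psi\in C_c^\infty(G)$, and put $\xi_n=\psi f_n$. There is a constant $C$ such that $\|\xi_n\|_2\leq C$ and $\limsup_n\|\gamma\cdot\xi_n-\xi_n\|_2\leq C|\gamma|$ for all $\gamma\in\Gamma\cap B_1$. Hence $\limsup_nD_\mu(\xi_n)\leq C\eps$ for all $\eps\leq1$ and $\mu\in\cM_\eps$. If $h_n\to1$, then \eqref{RG} gives $\limsup_n\|h_n\cdot\xi_n-\xi_n\|_2\leq C\eps$. As $\eps$ is arbitrary, $(\psi f_n)$ is relatively compact. As $\psi$ is arbitrary, so is $(f_n)$. Lemma \ref{seq} shows that $\Gamma\actson G$ has local spectral gap.

The converse is a special case of the next lemma. \qed

\begin{lemma}\label{converse}
If $\Gamma\actson G$ has local spectral gap, then every unitary representation $\pi$ of $G$ has restricted gap, with $C=2$.
\end{lemma}

\begin{proof}
Let $\eps>0$, and endow $B=B_{\eps/2}$ with the normalized Haar measure. Let $\nu$ be a symmetric probability measure on $\Gamma$ with full support and $\nu(1)\geq1/2$. Consider the Markov chain on $B$ which picks $\gamma$ according to $\nu$, moves from $x$ to $\gamma x$ if $\gamma x\in B$, and otherwise stays at $x$. (Such delayed walks appear in \cite{BISG17}.) Its transition operator $P$ on $L^2(B)$ is self-adjoint and positive.

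We claim that $\|P\|<1$ on the space $L^2_0(B)$ of functions with mean zero. Otherwise there are unit vectors $f_n\in L^2_0(B)$ with $\|\gamma\cdot f_n-f_n\|_{2,B\cap\gamma B}\to0$ for all $\gamma\in\Gamma$. Choose a locally finite partition of $G$ into Borel sets $E_j\subset\gamma_jB$, where $\gamma_j\in\Gamma$, $\gamma_0=1$ and $E_0=B$. The functions equal to $\gamma_j\cdot f_n$ on each $E_j$ form a non-trivial almost invariant sequence. This contradicts Lemma \ref{seq}(2).

Choose $n$ with $\|P^n\|\leq1/2$ on $L^2_0(B)$. Let $(x_0,\dots,x_n)$ be the stationary chain, and let $\mu\in\cM_\eps$ be the law of $x_nx_0^{-1}$. Given $\xi$, put $f(x)=\pi(x)^{-1}\xi$, and let $\zeta$ be the mean of $f$ on $B$. Then
\[D_\mu(\xi)^2=\mathbb E\|f(x_n)-f(x_0)\|^2=2\langle(1-P^n)f,f\rangle\geq\mathbb E\|f(x_0)-\zeta\|^2=\mathbb E\|\xi-\pi(x_0)\zeta\|^2.\]
Let $b\in L^1(G)$ be the normalized indicator function of $B$. We obtain $\|\xi-\pi(b)\zeta\|\leq D_\mu(\xi)$. Hence $\|\pi(h)\xi-\xi\|\leq2D_\mu(\xi)+\|h\cdot b-b\|_1\|\xi\|$, and $\|h\cdot b-b\|_1\leq\eps$ for $h$ near $1$.
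\end{proof}

\subsection{Deducing Theorem \ref{B}}

By Theorem \ref{A}, we may assume that $G=\bar G$. Fix $i$, put $H=G_i$, and let $\lambda$ be the representation of $G$ on $L^2(H)$. By Theorem \ref{C}, it suffices to show that each of the three conditions implies that $\lambda$ has restricted gap. We regard representations of $H$ as representations of $G$ through $\theta_i$. Condition (2) takes the most work and is treated last.

\subsubsection*{Condition (1)}
Let $\eps>0$, and partition the compact group $G$ into $M$ Borel sets $E$ with $E^{-1}E\subset B_\eps$. By spectral gap, there is a symmetric probability measure $\nu$ on $\Gamma$ whose norm on $L^2_0(H)$ is at most $(8M)^{-1/2}$. The Cauchy--Schwarz inequality gives $\nu*\nu(B_\eps)\geq\sum_E\nu(E)^2\geq1/M$. So the normalized restriction $\mu\in\cM_\eps$ of $\nu*\nu$ to $B_\eps$ satisfies $\mu\leq M\,\nu*\nu$.

Let $\tau$ be an irreducible unitary representation of $H$ of dimension $n\geq8M$. Let $\xi$ be a unit vector, and let $p$ be the projection onto $\C\xi$. By Schur's lemma, the conjugation representation on traceless matrices is a sum of subrepresentations of $L^2_0(H)$. Splitting $p$ into its scalar and traceless parts, we get
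\[\int|\langle\tau(\gamma)\xi,\xi\rangle|^2\dd\mu(\gamma)\leq M\,\Big\|\int\tau(\gamma)p\tau(\gamma)^{-1}\dd\nu(\gamma)\Big\|_{\rm HS}^2\leq M\Big(\frac1n+\frac1{8M}\Big)\leq\frac14.\]
Therefore $D_\mu(\xi)^2=2-2\operatorname{Re}\int\langle\tau(\gamma)\xi,\xi\rangle\dd\mu(\gamma)\geq1$.

The compact simple group $H$ has only finitely many irreducible representations of dimension less than $8M$. So $\|\xi\|\leq D_\mu(\xi)$ on the orthogonal complement of a finite dimensional invariant subspace of $L^2(H)$. On that subspace $\lambda$ is norm continuous. This proves \eqref{RG}, with $C=2$.

\subsubsection*{Condition (3)}
Let $d=\dim H$, and let $O\subset H^d$ be a non-empty open set of tuples which generate dense subgroups. We view $a\in H^d$ as a homomorphism from the free group $\mathbb F_d$ to $H$. Fix $\eps>0$. For a finitely supported probability measure $\omega$ on $\mathbb F_d$ with rational weights and a rational number $r>0$, let $O(\omega,r)$ be the set of $a\in O$ such that $a_*\omega$ is supported in $H\cap B_\eps$ and
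\[\|\lambda(h)\xi-\xi\|\leq2D_{a_*\omega}(\xi)+5\eps\|\xi\|\quad\text{for all }\xi\in L^2(H)\text{ and }h\in H\cap B_r.\]
These countably many sets are closed in $O$. They cover $O$, by Lemma \ref{converse} applied to $a(\mathbb F_d)<H$. Indeed, changing a measure by $\eps^2$ in $\ell^1$-norm changes $D_\mu(\xi)$ by at most $2\eps\|\xi\|$. By Baire's theorem, some $O(\omega,r)$ has non-empty interior.

Since $\Gamma$ is dense in $G$, there is $b\in\Gamma^d$ whose $H$-component lies in $O(\omega,r)$ and whose other components are as close to $1$ as we wish. As $\omega$ has finite support, we can arrange that $b_*\omega\in\cM_{2\eps}$. So $\lambda$ has restricted gap.

\subsubsection*{Condition (2)}
We identify $H$ with $\Ad(H)$. Replacing $\Gamma$ by a finitely generated subgroup which is still dense in $G$, we may assume that the entries of $\theta_i(\Gamma)$ lie in a number field $K\subset\R$. For $L\subset H$, let $L^{(\delta)}$ be the $\delta$-neighborhood of $L$ for the Hilbert--Schmidt norm. We use the following result of Boutonnet, Ioana and Salehi Golsefidy.

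\begin{theorem}[{\cite[Theorem 6.7]{BISG17}}]\label{BISG}
Let $H$ be a connected simple Lie group with trivial center, let $B\subset H$ be a bounded measurable set, and let $c_1,c_2>0$. There are $c,\eps_0>0$ with the following property. Let $0<\eps<\eps_0$, and let $\mu$ be a symmetric probability measure supported in $\{1\}^{(\eps)}$. Assume that for every small enough $\delta>0$ and every proper closed connected subgroup $L<H$,
\[\mu^{*2n}(L^{(\delta)})\leq\delta^{c_1},\quad\text{where }n=\Big\lfloor c_2\frac{\log(1/\delta)}{\log(1/\eps)}\Big\rfloor.\]
Then there is a finite dimensional subspace $V\subset L^2(B)$ such that $\|\mu*f\|_2\leq\eps^c\|f\|_2$ for all $f\in L^2(B)\ominus V$.
\end{theorem}

We need such measures which are moreover supported near $1$ in all the other factors of $G$. The construction follows the plan of \cite[Section 3]{BISG17}, which draws on \cite{SGV12,BY13}: one uses a local field, then a bound on heights, then the pigeonhole principle. In the first step we replace ping-pong by the averaging argument of Powers \cite{Po75}.

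\begin{lemma}\label{powers}
Let $\tau:H\to\SL_N(\C)$ be a non-trivial irreducible representation such that $\tau(\Gamma)\subset\SL_N(K')$ for a number field $K'$. For every $\eta>0$ there is a symmetric finitely supported $\nu\in\cM_\eta$ whose norm on $\ell^2(\bP^{N-1}(K'))$ is at most $1/2$.
\end{lemma}

\begin{proof}
Choose $\gamma_n\in\Gamma$ such that $\gamma_n\to1$ in $G$ and the $\tau(\gamma_n)$ are pairwise distinct. As $\Gamma$ is finitely generated, $\tau(\Gamma)$ is discrete in a product of finitely many groups $\SL_N(k)$, where $k$ runs over completions of $K'$. So $(\tau(\gamma_n))$ is unbounded over one of these local fields $k$. After passing to a subsequence, there are scalars $t_n\to0$ in $k$ such that $t_n\tau(\gamma_n)$ converges to a matrix $A\neq0$. Note that $\det A=0$. Thus
\[Z=\bP(\ker A)\cup\bP(\operatorname{im}A)\subset\bP^{N-1}(k)\]
is a union of two proper subspaces. If $O$ is an open neighborhood of $Z$, then $\gamma_n$ maps the complement of $O$ into $O$ for all large $n$.

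The group $\tau(\Gamma)$ is dense in $\tau(H)$. So it is absolutely irreducible and its Zariski closure is connected. Both properties persist over $k$. Hence every finite subset of $\bP^{N-1}(k)$ is disjoint from some translate $gZ$, $g\in\Gamma$. Put $q=16N$, and choose $g_1,\dots,g_q\in\Gamma$ inductively so that $g_jZ$ contains no irreducible component of any non-empty intersection of earlier translates. All these intersections are finite unions of subspaces, and each further translate lowers the dimension. So any $N$ of the sets $g_jZ$ have empty intersection. By compactness, the same holds for the sets $O_j=g_jO$, if $O$ is a small enough open neighborhood of $Z$.

For large $n$, the element $s_j=g_j\gamma_ng_j^{-1}$ lies in $B_\eta$ and maps the complement of $O_j$ into $O_j$. For a unit vector $f\in\ell^2(\bP^{N-1}(k))$ this gives $|\langle s_j\cdot f,f\rangle|\leq2\|1_{O_j}f\|$. Therefore
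\[\frac1q\sum_{j=1}^q|\langle s_j\cdot f,f\rangle|\leq2\Big(\frac1q\sum_{j=1}^q\|1_{O_j}f\|^2\Big)^{1/2}\leq2\sqrt{N/q}=\frac12.\]
We let $\nu$ be the average of the Dirac masses at $s_1^{\pm1},\dots,s_q^{\pm1}$.
\end{proof}

In the next lemma it is essential that $c_0$ does not depend on $\eta$.

\begin{lemma}\label{escape}
There is $c_0>0$ with the following property. For every $\eta>0$ there are a symmetric finitely supported $\nu\in\cM_\eta$ and $C_1>0$ such that
\[\nu^{*n}\big(\{\gamma:\theta_i(\gamma)\in L^{(e^{-C_1n})}\}\big)\leq e^{-c_0n}\]
for all $n\geq1$ and all proper closed connected subgroups $L<H$.
\end{lemma}

\begin{proof}
Let $\sigma$ be the representation of $H$ on the exterior algebra $\bigwedge\fh$. Let $W$ be the $K$-span of $\sigma(\Gamma)$. It is an algebra of matrices over $K$, of some dimension $w$. Its real span $W_\R$ is the span of $\sigma(H)$, on which $H$ acts by left multiplication. By density and Weyl's theorem on complete reducibility, $\bigwedge W$ splits over some number field $K'$ as a direct sum of absolutely irreducible $\Gamma$-modules, each coming from a representation of $H$.

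Let $\tau_1,\dots,\tau_p$ be the non-trivial summands, and let $\nu$ be the average of the $p$ measures given by Lemma \ref{powers}. On the $\ell^2$-space of the projective space of each $\tau_j$, the norm of $\nu$ is at most $e^{-c_0}:=1-1/(2p)$.

Let $A\subsetneq W$ be a proper unital subalgebra. The line $\bigwedge^{\dim A}A$ is fixed by every $\gamma$ with $\sigma(\gamma)\in A$. It is not fixed by $\Gamma$, since $\sigma(\Gamma)A\subset A$ would imply $A=W$. So it projects onto a line $x$ in one of the $\tau_j$, and $x$ is again fixed by all these $\gamma$. Testing $\nu^{*n}$ on the Dirac function at $x$, we get
\[\nu^{*n}(\{\gamma:\sigma(\gamma)\in A\})\leq e^{-c_0n}.\]
Let $\Omega$ be the set of $\gamma$ in the support of $\nu^{*n}$ with $\theta_i(\gamma)\in L^{(e^{-C_1n})}$. It remains to show that, if $C_1$ is large, the unital $K$-algebra generated by $\sigma(\Omega)$ is proper in $W$.

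Enlarging $L$ if necessary, we may assume that $\dim L\geq1$. Let $v\in\bigwedge\fh$ be a unit vector spanning the top exterior power of the Lie algebra of $L$. Consider the seminorm $\beta(M)=\operatorname{dist}(Mv,\R v)$ on $W_\R$, which vanishes on $\sigma(L)$. No non-zero proper subspace of $\fh$ is $H$-invariant, and Grassmannians are compact. So the maximum of $\beta$ on the unit ball of $W_\R$ is at least some $b>0$ independent of $L$.

Suppose that $\sigma(\Omega)$ generates $W$. Then $W$ has a basis $M_1,\dots,M_w$ consisting of products of at most $w$ elements of $\sigma(\Omega)$. In what follows, $C$ may depend on $\nu$, but not on $n$, $L$ or $C_1$. The elements of $\theta_i(\Omega)$ have norm at most $e^{Cn}$, and $\sigma$ is polynomial. Hence
\[\beta(M_j)\leq e^{(C-C_1)n}.\]
The entries of the $M_j$ lie in $K$ and have a common denominator at most $e^{Cn}$. All their Galois conjugates have modulus at most $e^{Cn}$. The same then holds for the $w\times w$ minors of the coordinate matrix of $(M_1,\dots,M_w)$. A non-zero algebraic integer has norm at least $1$ in absolute value, so a non-zero minor has modulus at least $e^{-Cn}$. By Cramer's rule, each element of the unit ball of $W_\R$ is a combination of the $M_j$ with coefficients bounded by $e^{Cn}$. We obtain $b\leq e^{(C-C_1)n}$. If $C_1$ is large enough, this fails for every $n\geq1$.
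\end{proof}

We can now finish the proof. Balls in $G$ have at most exponential volume growth. So there is $C_0$, depending only on $G$, such that for small $\eps$ the ball $B_{2\log(1/\eps)}$ can be partitioned into at most $\eps^{-C_0}$ Borel sets $E$ with $E^{-1}E\subset B_{\eps^2}$. Put $\eta=\min(1,c_0/C_0)$, and fix $\nu$ and $C_1$ as in Lemma \ref{escape}.

For small $\eps$, let $N=\lceil\eta^{-1}\log(1/\eps)\rceil$. Then $\nu^{*N}$ is supported in $B_{2\log(1/\eps)}$. By the Cauchy--Schwarz inequality,
\[\nu^{*2N}(B_{\eps^2})\geq\eps^{C_0}\geq e^{-c_0N}.\]
Let $\mu\in\cM_{\eps^2}$ be the normalized restriction of $\nu^{*2N}$ to $B_{\eps^2}$, and let $\bar\mu$ be its image in $H$. Then $\bar\mu$ is symmetric and supported in $\{1\}^{(\eps)}$. Since $\mu^{*2n}\leq e^{2c_0Nn}\nu^{*4Nn}$, Lemma \ref{escape} gives, for all $n\geq1$,
\[\bar\mu^{*2n}(L^{(\delta)})\leq e^{-2c_0Nn}\quad\text{whenever }4C_1Nn\leq\log(1/\delta).\]
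Put $c_1=c_0/(8C_1)$ and $c_2=\eta/(8C_1)$. If $n$ is as in Theorem \ref{BISG} and $\delta$ is small, then $4C_1Nn\leq\log(1/\delta)$ and $2c_0Nn\geq c_1\log(1/\delta)$. So $\bar\mu$ satisfies the hypothesis of that theorem, with constants $c_1,c_2$ which do not depend on $\eps$.

Fix a compact neighborhood $B$ of $1$ in $H$, and let $c$ and $V$ be given by Theorem \ref{BISG}. Let $f\in L^2(B)$, and let $f_0$ be its projection onto $V$. Then $\|f-\bar\mu*f_0\|_2\leq D_\mu(f)+\eps^c\|f\|_2$. Since $V$ has finite dimension, there is $0<r\leq\eps$ such that
\begin{equation}\label{onB}
\|h\cdot f-f\|_2\leq2D_\mu(f)+3\eps^c\|f\|_2\quad\text{for all }f\in L^2(B)\text{ and }h\in B_r.
\end{equation}
By Minkowski's inequality, \eqref{onB} also holds for functions with values in a Hilbert space.

Fix $\psi\in C_c^\infty(H)$ supported in $B$, with $\|\psi\|_2=1$. Given $\xi\in L^2(H)$, define $f:H\to L^2(H)$ by $f(x)=\psi(x)\lambda(x)^{-1}\xi$. Then $(g\cdot f)(x)=(g\cdot\psi)(x)\,\lambda(x)^{-1}\lambda(g)\xi$, so
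\[\big|\,\|g\cdot f-f\|_2-\|\lambda(g)\xi-\xi\|\,\big|\leq\|g\cdot\psi-\psi\|_2\,\|\xi\|\leq C|g|\,\|\xi\|\quad\text{for all }g\in G.\]
Applying \eqref{onB} to $f$, we get $\|\lambda(h)\xi-\xi\|\leq2D_\mu(\xi)+(3\eps^c+C\eps)\|\xi\|$ for all $h\in B_r$. Thus $\lambda$ has restricted gap, and Theorem \ref{B} is proved. \qed

\subsection{Proof of Corollary \ref{D}}

Perfectness is necessary by Theorem \ref{A}. Conversely, assume that $G$ is perfect. The Lie algebra $\fg_i$ of $G_i$ has a basis with rational structure constants. In this basis, the elements of $G_i=\operatorname{Aut}(\fg_i)^\circ$ with algebraic entries form a dense subgroup $\Gamma_i$. The group $\theta^{-1}(\Gamma_1\times\dots\times\Gamma_\ell)$ is dense in $G$, so it contains a countable dense subgroup. Theorem \ref{B} applies to that subgroup.

Now let $\Gamma<G$ be as in Theorem \ref{B}, so that $\Gamma\actson G$ has local spectral gap. Each of (1) and (2) is equivalent to this property by \cite[Theorem 7.1]{BISG17}. Item (3) follows from it by \cite[Lemma 4.2]{BI20}, and item (4) by Lemma \ref{seq}. \qed

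\end{document}
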